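\documentclass[journal,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb{E}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{policy}{Policy}
\newtheorem{definition}{Definition}

\begin{document}
\title{A Timer-Based Method for Selecting a Maximal Independent Set
in Optimal Time in Radio and Beeping Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A maximal independent set (MIS) provides a multihop wireless network
with local coordinators. For $n$ half-duplex terminals and an arbitrary
topology, the best running times known to us for selecting one are
$O(\log^2 n)$ rounds in the beeping model and $O(\log^3 n)$ rounds in
radio networks without collision detection. Each is a logarithmic
factor above the lower bound. We close both gaps. Our scheme repeats
a timer race, like that of opportunistic relay selection, throughout
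the network.
Each node adjusts the rate of its timer according to what it hears, and
no decision is ever verified or made final during the run. We show that
$O(\log n)$ races suffice even if every observation may be wrong with a
small constant probability, with arbitrary correlation among the
errors. It follows that the round complexity of MIS is $\Theta(\log n)$
in the beeping model, $\Theta(\log n/(1-2\eta)^2)$ if received bits are
flipped with probability $\eta$, and $\Theta(\log^2 n)$ in radio
networks without collision detection.
\end{abstract}

\section{Introduction}
This paper presents and analyzes a distributed rule by which wireless
terminals select a maximal independent set of their communication
graph. No two selected terminals may be neighbors, and every other
terminal must have a selected neighbor. The terminals do not know the
topology and cannot listen while they transmit.

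With reliable point-to-point messages, the algorithms of Luby
\cite{Luby} and of Alon, Babai and Itai \cite{ABI} solve the problem in
$O(\log n)$ rounds. In the \emph{beeping} model \cite{CK}, a listener
learns only whether some neighbor is transmitting. Jeavons, Scott and
Xu \cite{JSX} obtained $O(\log n)$ rounds there, under the additional
assumption that a transmitter also senses its neighbors. Without that
assumption, the algorithms of Afek et al.\ \cite{Afek}, Holzer and
Lynch \cite{HL} and Casteigts et al.\ \cite{CMRZ} take $O(\log^2 n)$
rounds. Ashkenazi, Gelles and Leshem \cite{AGL} reached the same bound
with noisy receivers. The lower bound is $\Omega(\log n)$.

In a \emph{radio network} without collision detection, a listener
cannot even distinguish several transmitters from none, and
$\Omega(\log^2 n)$ rounds are necessary \cite{FFM,Newport}. Moscibroda
and Wattenhofer \cite{MW} matched this on unit disk graphs. For general
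graphs, Davies \cite{Davies} gave an $O(\log^3 n)$-round algorithm,
which leaves a gap of $\log n$. Banasik et al.\ \cite{Banasik} reduced
the number of rounds in which a node is awake to
$O(\log^2 n\log\log n)$, but did not reduce the running time.

The extra logarithm has a common source. A node joins the set
permanently once it believes that no neighbor is competing with it.
That belief must be correct with probability $1-1/\mathrm{poly}(n)$,
while a single observation has a constant chance of missing a
competitor. Each of the $\Theta(\log n)$ steps is therefore repeated
$\Theta(\log n)$ times.

We use instead a backoff rule whose steps resemble
the relay selection method of Bletsas, Khisti,
Reed and Lippman \cite{BKRL}. There, each candidate sets a timer
inversely proportional to a locally computed quality. The first to
expire sends a flag, and the others back off. The method fails when a
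second timer expires before the flag can be noticed, and its
reliability follows from the law of the earliest timers. That work
selects one relay in a single race. We run a similar race in all
neighborhoods at once, repeat it, and let the outcomes determine the
qualities. A clean win makes the winner's timer faster and its
neighbors' timers slower, so the next win is more likely to be clean
too. Collisions and missed flags are corrected by later races at no
separate cost.

\subsection{Key Contributions}
\begin{itemize}
\item We give a selection protocol with the following properties.
  \begin{itemize}
  \item A node stores one integer and needs no identifier.
  \item Observations may err with a small constant probability. The
  errors may be correlated and may depend on the past.
  \item With probability $1-\delta$, a node of degree $d$ holds its
  final decision after $O(\log(d+2)+\log(1/\delta))$ races.
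  \end{itemize}
\item We determine the round complexity of MIS on general graphs up to
constant factors.
  \begin{itemize}
  \item In the half-duplex beeping model it is
  $\Theta(\log n/(1-2\eta)^2)$ for every noise level $\eta\in[0,1/2)$
  (Theorem~\ref{thm:beep}).
  \item In radio networks without collision detection it is
  $\Theta(\log^2 n)$. With maximum degree $\Delta$, the protocol takes
  $O(\log n\log\Delta)$ rounds, which is optimal for
  $\Delta\ge\log_2^2 n$ (Theorem~\ref{thm:radio}).
  \end{itemize}
\end{itemize}
The upper bounds are the contribution. The matching lower bounds follow
known arguments, and we prove them so that both sides refer to the same
model.

Section~\ref{sec:desc} describes the protocol and compares it with
earlier ones. Section~\ref{sec:analysis} analyzes it over an abstract
unreliable channel. Section~\ref{sec:wireless} implements that channel
in the two wireless models, and Section~\ref{sec:concl} concludes.

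\section{Description of Timer-Based Selection}
\label{sec:desc}
The network is an undirected graph on $n$ nodes. Node $v$ has neighbor
set $N(v)$ and degree $d_v$, and $N[v]=N(v)\cup\{v\}$. Time is divided
into \emph{phases}, each containing one race. Throughout,
\[
K=2^{10},\qquad \varepsilon=2^{-22}.
\]

Node $v$ keeps an integer counter $c_v$, initially $0$, and its
\emph{weight} is $w_v=K^{-c_v}$. At the start of a phase it draws a
fresh, independent exponential variable $E_v$ of mean $1$ and sets its
timer to
\begin{equation}
T_v=E_v/w_v .
\end{equation}
It \emph{flags} in this phase if $T_v\le1$. Every node, whether it
flags or not, then receives a report, \emph{busy} or \emph{idle}. The
correct report for $v$ is busy if a node of $N(v)$ flags, and idle
otherwise.

\begin{definition}
The reports form a \emph{flag channel} if, conditionally on all earlier
phases and on all timers of the current phase, the report of each node
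is incorrect with probability at most $\varepsilon$.
\end{definition}

Nothing is assumed about the joint law of the errors. A prime will
denote a value at the end of the current phase.

\begin{policy}
\label{pol}
Every node updates its counter by
\begin{equation}
c_v'=\begin{cases}
c_v+1 & \text{if the report is busy},\\
c_v-1 & \text{if the report is idle and $v$ did not flag},\\
\min\{c_v-1,\,-1\} & \text{if the report is idle and $v$ flagged}.
\end{cases}
\end{equation}
A node is \emph{selected} while its counter is negative.
\end{policy}

\subsection{A note on Time Synchronization}
The nodes start together and agree on the phase boundaries. The timers
need not be run in real time, since a node only uses the bit
$\{T_v\le 1\}$. Their order matters in the analysis.
Section~\ref{sec:disc} relaxes the common start for noiseless beeps.

\subsection{A note on Knowledge of the Network}
Policy~\ref{pol} uses no information about the graph. An upper bound on
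$n$ is needed only to decide when to stop. The radio implementation
also uses a bound $\Delta$ on the degrees, and $\Delta=n-1$ is always
available.

\subsection{Comparison with adaptive-probability approaches}
Adapting transmission probabilities by constant factors is a standard
form of backoff; see \cite{Cai} for a recent account on a single shared
channel. It was applied to MIS in \cite{JSX} and by Ghaffari
\cite{Ghaffari}. Our case analysis is modeled on Ghaffari's, in which
either uncrowded nodes near $v$ carry substantial weight or the
contention around $v$ falls. The closest protocol is the
self-stabilizing one of Giakkoupis, Turau and Ziccardi \cite{GTZ}. It
also has signed levels, a jump after an unanswered beep and no
permanent decisions, but it assumes reliable full-duplex beeps.
Replacing repetition by a counter that drifts toward the right answer
is familiar from noisy searching \cite{FRPU}.

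Our scheme differs in two respects.
\begin{itemize}
\item An apparent win brings a nonnegative counter only to $-1$.
Further confidence is gained one phase at a time, so a false win has
little effect.
\item The analysis never conditions on a phase being free of errors. It
uses one potential function whose factors are controlled by their first
moments alone.
\end{itemize}

\section{Probabilistic Analysis of Timer-Based Selection}
\label{sec:analysis}
Write $w(S)=\sum_{u\in S}w_u$, and let $W_u=w(N(u))$ be the contention
around $u$. In statements about a single phase, probabilities and
expectations are conditional on all earlier phases. Thus $u$ flags with
probability $1-e^{-w_u}\le w_u$, and no neighbor of $u$ flags with
probability $e^{-W_u}$.

\begin{definition}
The \emph{score} of $u$ is
\begin{equation}
L_u=2^{c_u}+8W_u .
\end{equation}
Node $u$ is \emph{locked} if $L_u<1$, and \emph{crowded} if
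$W_u\ge16$. Node $v$ is \emph{settled} if $N[v]$ contains a locked
node.
\end{definition}

If $u$ is locked, then $c_u\le-1$ and $W_u<1/8$. Hence $u$ is selected
and $w_u\ge K$, while each neighbor of $u$ is crowded and has counter
at least $1$.

\subsection{Calculating the probability of a clean win}
The first result says that a race among uncrowded nodes locks its
winner with a probability that does not depend on the number of
competitors.

\begin{theorem}
\label{thm:race}
Let $S$ be a set of nodes, none of them crowded at the start of a
phase. Then
\begin{equation}
\Pr\left(L_u'\le\tfrac34\text{ for some }u\in S\right)\ge
\tfrac12\,e^{-16}\left(1-e^{-w(S)}\right).
\end{equation}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:phase}.
\end{IEEEproof}

We also need the expected effect of a phase on a single node.

\begin{lemma}
\label{lem:drift}
For every node $u$:
\begin{enumerate}
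\item[(a)] $\E w_u'\le 2Kw_u$.
\item[(b)] If $u$ is crowded, then $\E w_u'\le w_u/4$.
\item[(c)] If $W_u\le1/8$, then $\E\,2^{c_u'}\le\frac34\,2^{c_u}$.
\item[(d)] If $u$ is locked, then $\E L_u'\le\frac34L_u$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:phase}.
\end{IEEEproof}

\subsection{Results}
\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that the following holds for
every graph, every flag channel, every node $v$ and every
$\delta\in(0,1/2]$. With probability at least $1-\delta$, node $v$ is
settled at the end of every phase
\[
t\ge C\left(\log(d_v+2)+\log(1/\delta)\right),
\]
and its decision is the same at all these times. Whenever all nodes are
settled, the selected nodes form an MIS.
\end{theorem}

\begin{IEEEproof}
Fix $v$ and define
\[
M=\min\Big\{1,\min_{u\in N[v]}L_u\Big\},\qquad
X=1+2^{c_v},\qquad Y=1+32W_v .
\]
Then $M<1$ exactly when $v$ is settled. A counter rises by at most one
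per phase, so this and Lemma~\ref{lem:drift}(a) give
\begin{equation}
\label{eq:crude}
\E X'\le2X,\qquad \E Y'\le 2^{11}Y .
\end{equation}
Let $S$ be the set of uncrowded nodes in $N[v]$, and put
\[
\gamma=2^{-20},\qquad q=\tfrac12e^{-16}(1-e^{-\gamma}).
\]
At the start of each phase, one of four cases holds.

\emph{Case 1: $M<1$.} Some locked $u\in N[v]$ has $L_u=M$. By
Lemma~\ref{lem:drift}(d),
\[
\E M'\le\E L_u'\le\tfrac34M\le(1-q/4)M .
\]

\emph{Case 2: $M=1$ and $w(S)\ge\gamma$.} Always $M'\le1$. By
Theorem~\ref{thm:race}, $M'\le3/4$ with probability at least $q$. Hence
$\E M'\le(1-q/4)M$ again.

In the remaining cases $M=1$ and $w(S)<\gamma$, so $M'\le M$. Apply
Lemma~\ref{lem:drift}(b) to the crowded neighbors of $v$ and
Lemma~\ref{lem:drift}(a) to the others. This gives
$\E W_v'\le W_v/4+2K\gamma$, and therefore
\begin{equation}
\label{eq:Y}
\E Y'\le\tfrac{17}{16}+8W_v .
\end{equation}

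\emph{Case 3: $M=1$, $w(S)<\gamma$ and $W_v>1/8$.} The right side of
\eqref{eq:Y} is at most $\frac12+16W_v=Y/2$.

\emph{Case 4: $M=1$, $w(S)<\gamma$ and $W_v\le1/8$.} Now $v\in S$, so
$w_v<1$ and $2^{c_v}\ge2$. By Lemma~\ref{lem:drift}(c),
\[
\E X'\le1+\tfrac34\,2^{c_v}\le\tfrac56X .
\]
Also, \eqref{eq:Y} gives $\E Y'\le\frac{17}{16}Y$.

Together with \eqref{eq:crude}, we have the following upper bounds:
\[
\begin{array}{c|ccc}
\text{Case} & \E M'/M & \E X'/X & \E Y'/Y\\ \hline
1,\,2 & 1-q/4 & 2 & 2^{11}\\
3 & 1 & 2 & 1/2\\
4 & 1 & 5/6 & 17/16
\end{array}
\]
Let $a=q/256$ and define the potential
\begin{equation}
\Phi=M^{1/2}X^{a}Y^{2a}.
\end{equation}
The three exponents sum to less than one. H\"older's inequality
therefore gives, whatever the dependence among $M'$, $X'$ and $Y'$,
\[
\frac{\E\Phi'}{\Phi}\le
\left(\frac{\E M'}{M}\right)^{1/2}
\left(\frac{\E X'}{X}\right)^{a}
\left(\frac{\E Y'}{Y}\right)^{2a}.
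\]
In Cases 1 and 2 the right side is at most
$\exp(-q/8+23a\ln2)\le e^{-16a}$. In Case 3 it is at most $2^{-a}$. In
Case 4 it is at most $(1445/1536)^a$. So in every case
\begin{equation}
\label{eq:contract}
\E\Phi'\le 0.95^{a}\,\Phi .
\end{equation}

Let $\Phi_t$ be the potential after $t$ phases. By \eqref{eq:contract}
it is a nonnegative supermartingale, and
$\Phi_0\le2^a(1+32d_v)^{2a}$. Since $X,Y\ge1$, we have $\Phi_t\ge1$
whenever $v$ is not settled. The maximal inequality for nonnegative
supermartingales gives
\[
\Pr(v\text{ is unsettled at some }t\ge t_0)\le\E\Phi_{t_0}
\le\left(0.95^{t_0}\cdot2(1+32d_v)^2\right)^a .
\]
This is at most $\delta$ for some
$t_0=O(\log(d_v+2)+\log(1/\delta))$.

Next suppose that $v$ is settled at both ends of a phase. A node that
is locked at the start has counter at most $0$ at the end. Its weight
is then at least $1$, so none of its neighbors is locked at the end. If
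$v$ was locked at the start, it must therefore be locked at the end,
and it is selected at both times. If a neighbor of $v$ was locked at
the start, then $v$ is not locked at the end. It thus has a locked
neighbor at both times and is selected at neither.

Finally, a settled node is either selected with no selected neighbor,
or unselected with a selected neighbor. If this holds for all nodes,
the selected set is independent and maximal.
\end{IEEEproof}

\section{Optimal Selection over Wireless Channels}
\label{sec:wireless}
It remains to realize a flag channel. Only a constant error probability
is required, and this is where the logarithmic factor is saved.

\subsection{Channel Model}
Time consists of synchronous rounds. In each round a node either
transmits or listens, and a transmitter receives nothing.

In the \emph{beeping model with noise} $\eta\in[0,1/2)$, a listener
receives the bit $1$ if some neighbor transmits and $0$ otherwise. The
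bit is flipped with probability $\eta$, independently across nodes and
rounds. The usual beeping model is the case $\eta=0$.

In the \emph{radio model}, a listener receives a message if exactly one
neighbor transmits. Otherwise it receives nothing and cannot tell why.

All nodes run the same algorithm with independent random tapes. They
know $n$, and also $\eta$ in the beeping model or a degree bound
$\Delta\ge2$ in the radio model.

\begin{definition}
An algorithm \emph{solves MIS in $R$ rounds} if, on every admissible
$n$-node graph, each node outputs a bit after $R$ rounds and, with
probability at least $1-1/n$, the nodes that output $1$ form an MIS.
\end{definition}

Take $\delta=n^{-2}$ in Theorem~\ref{thm:main} and apply a union bound
over the nodes. Then $O(\log n)$ phases over any flag channel solve
MIS. Any smaller inverse polynomial failure probability costs only a
constant factor.

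\subsection{Beeping Networks}
For constant $\eta$, the earlier bound is $O(\log^2n)$ rounds
\cite{Afek,HL,AGL}. Timer-based selection attains the optimal order in
both $n$ and $\eta$.

\begin{theorem}
\label{thm:beep}
In the beeping model with noise $\eta\in[0,1/2)$, the least number of
rounds in which MIS can be solved is
$\Theta\left(\log n/(1-2\eta)^2\right)$, with absolute implied
constants.
\end{theorem}

\begin{IEEEproof}
Put $g=1-2\eta$ and $\theta=\eta+g/4$. A phase consists of
$k=\lceil32g^{-2}\ln(1/\varepsilon)\rceil$ rounds. In each round, a
node that flags transmits with probability $1/2$, independently, and
every node that does not transmit listens. Node $v$ records $0$ if it
transmits, and the received bit minus $\theta$ if it listens. Its
report is busy if the sum of its records is positive.

Given the flags, the records of $v$ are independent and lie in
$[-\theta,1-\theta]$. In each round, $v$ listens with probability at
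least $1/2$, independently of its neighbors. If no neighbor flags, the
received bit has mean $\eta$, so a record has mean at most $-g/8$. If
some neighbor flags, the received bit has mean at least $\eta+g/2$, so
a record has mean at least $g/8$. By Hoeffding's inequality, the report
is incorrect with probability at most $\exp(-kg^2/32)\le\varepsilon$.

This is a flag channel with $O(g^{-2})$ rounds per phase, and
Theorem~\ref{thm:main} gives the upper bound. The lower bound is
Lemma~\ref{lem:lowbeep} in Appendix~\ref{app:lower}.
\end{IEEEproof}

\subsection{Radio Networks without Collision Detection}
Here the earlier bound for general graphs is $O(\log^3n)$ rounds
\cite{Davies}. We send flags with a constant number of sweeps of the
Decay procedure of Bar-Yehuda, Goldreich and Itai \cite{BGI}.

\begin{theorem}
\label{thm:radio}
In the radio model with maximum degree at most $\Delta$, MIS can be
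solved in $O(\log n\log\Delta)$ rounds. If
$\log_2^2n\le\Delta\le n-1$, then $\Omega(\log n\log\Delta)$ rounds are
necessary. In particular, the complexity on general graphs is
$\Theta(\log^2n)$.
\end{theorem}

\begin{IEEEproof}
A sweep has rounds $j=1,\dots,\lfloor\log_2\Delta\rfloor+1$. In round
$j$, a node that flags transmits with probability $2^{-j}$,
independently, and every node that does not transmit listens. A phase
consists of $\lceil11\ln(1/\varepsilon)\rceil$ sweeps. The report of a
node is busy if it receives any message during the phase.

If no neighbor of $v$ flags, the report is correct. Suppose that
$d\ge1$ neighbors flag. Consider round $j=\lfloor\log_2d\rfloor+1$ of a
sweep and put $p=2^{-j}$, so that $p\le1/2$ and $1/2\le dp<1$. Node $v$
receives a message in this round with probability at least
\[
(1-p)\,dp\,(1-p)^{d-1}\ge\frac12\cdot\frac12\cdot\frac1e>\frac1{11}.
\]
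Given the flags, the sweeps are independent, so the report is incorrect
with probability at most $\varepsilon$.

This is a flag channel with $O(\log\Delta)$ rounds per phase, and
Theorem~\ref{thm:main} gives the upper bound. The lower bound is
Lemma~\ref{lem:lowradio} in Appendix~\ref{app:lower}.
\end{IEEEproof}

\subsection{Discussion}
\label{sec:disc}
\subsubsection{Collision Detection and Energy}
If listeners can tell silence from a collision, a radio network can
simulate noiseless beeps. Theorem~\ref{thm:beep} then gives $O(\log n)$
rounds on general graphs. This order was known for graphs of bounded
growth \cite{SW}, while \cite{Banasik} uses $O(\log^2n)$ rounds in
general. Without collision detection, Theorem~\ref{thm:radio} also
bounds the number of awake rounds by $O(\log^2n)$, which removes the
factor $\log\log n$ from the bound of \cite{Banasik}.

\subsubsection{Waking by Beeps}
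Suppose that beeps are noiseless, and that nodes wake at arbitrary
times or on hearing a beep, as in \cite{Afek}. Let $v$ beep in its
first active round $t_v$. Then $|t_u-t_v|\le1$ for neighbors $u$ and
$v$. To simulate round $i\ge1$, a transmitter $v$ beeps at time
$t_v+3i$, and a listener $v$ listens from $t_v+3i-1$ to $t_v+3i+1$.
This window contains exactly the neighbors' beeps for round $i$. Thus,
with high probability, every node holds its final decision $O(\log n)$
rounds after it wakes.

\subsubsection{Limitations}
The constants in the analysis are very large, and we have not optimized
them. We do not treat arbitrary wake-up times without a common clock
when sleeping nodes cannot be woken. For $\Delta<\log_2^2n$ we do not
claim that the dependence on $\Delta$ in Theorem~\ref{thm:radio} is
optimal.

\section{Conclusion}
\label{sec:concl}
A timer race like that used to choose one relay can select a maximal
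independent set of an arbitrary network, if it is repeated and each
outcome adjusts the timer rates. The process tolerates a constant rate
of wrong observations, so no individual step has to be made reliable.
This removes a logarithmic factor from the running time in the beeping
model and in radio networks, and matches the lower bounds in both.

\appendices
\section{Probabilistic Analysis of a Single Phase}
\label{app:phase}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:race}]
For $u\in S$, let $F_u$ be the event that $T_u$ is the smallest timer
in $S$, that $T_u\le1$, and that every neighbor of $u$ has a timer
larger than $1$. Ties have probability zero, so these events are
disjoint. Given $T_u=s\le1$, the event requires the timers in
$S\setminus N[u]$ to exceed $s$ and those in $N(u)$ to exceed $1$.
Hence
\[
\Pr(F_u)=\int_0^1w_ue^{-sw_u}\,e^{-s\,w(S\setminus N[u])}\,
e^{-W_u}\,ds\ \ge\ e^{-16}\int_0^1w_ue^{-s\,w(S)}\,ds .
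\]
Summing over $u\in S$, one of the events occurs with probability at
least $e^{-16}(1-e^{-w(S)})$.

Now condition on timers for which $F_u$ holds. The correct report is
idle for $u$ and busy for each of its neighbors. Let $Z$ be the total
weight of the neighbors whose reports are incorrect. Then
$\E Z\le16\varepsilon=2^{-18}$, so $Z>2^{-16}$ with probability at most
$1/4$. The report of $u$ is incorrect with probability at most
$\varepsilon\le1/4$.

With probability at least $1/2$, neither of these happens. Then
$c_u'\le-1$. No neighbor of $u$ flagged, so a neighbor's weight is
divided by $K$ after a correct report and multiplied by $K$ after an
incorrect one. Therefore
\[
W_u'\le\frac{16}{K}+KZ\le\frac1{64}+\frac1{64}=\frac1{32},
\]
and $L_u'\le\frac12+\frac14=\frac34$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:drift}]
By Policy~\ref{pol}, $w_u'=w_u/K$ after a busy report. After an idle
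report, $w_u'\le Kw_u+K\,\mathbf 1\{u\text{ flags}\}$.

(a) The last inequality holds after either report, and $u$ flags with
probability at most $w_u$.

(b) The timers are independent. So, conditionally on $T_u$, the report
is idle with probability at most $e^{-W_u}+\varepsilon$. Hence
\[
\E w_u'\le\frac{w_u}{K}+2Kw_u\left(e^{-16}+\varepsilon\right)
\le\frac{w_u}4 .
\]

(c) The report is busy with probability at most
$W_u+\varepsilon\le1/6$. A busy report doubles $2^{c_u}$, and an idle
report at least halves it. Hence
\[
\E\,2^{c_u'}\le\left(\tfrac12+\tfrac32\cdot\tfrac16\right)2^{c_u}
=\tfrac34\,2^{c_u}.
\]

(d) A locked node satisfies the hypothesis of (c), and all its
neighbors are crowded. By (b) and (c),
$\E L_u'\le\frac34\,2^{c_u}+2W_u\le\frac34L_u$.
\end{IEEEproof}

\section{Lower Bound Analysis}
\label{app:lower}
Bounds of this kind are known \cite{AGL,FFM,Newport}. The second proof
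adapts the hitting-set argument of Alon, Bar-Noy, Linial and Peleg
\cite{ABLP}. Throughout, $n$ is sufficiently large.

\begin{lemma}
\label{lem:lowbeep}
If MIS is solved in $R$ rounds in the beeping model with noise $\eta$,
then $R=\Omega(\log n/(1-2\eta)^2)$.
\end{lemma}

\begin{IEEEproof}
Compare the empty graph with the graph whose only edge is $\{u,v\}$. In
the empty graph, the $R$ actions and the output of a node form a random
string of $R+1$ bits. The strings of $u$ and $v$ are independent and
identically distributed, so they agree with probability at least
$2^{-R-1}$. If they agree, neither node listens while the other
transmits. With the same tapes and noise, adding the edge then changes
nothing, and the two equal outputs are an error. Thus
$2^{-R-1}\le1/n$, which proves the lemma for $\eta<1/4$.

Let $\eta\ge1/4$. Let $P$ and $Q$ be the joint laws of the tapes and
received bits of $u$ and $v$, without and with the edge. In each round
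the edge affects the conditional law of at most one received bit. By
the chain rule for relative entropy,
\[
D(P\|Q)\le R\,(1-2\eta)\ln\frac{1-\eta}{\eta}\le4R(1-2\eta)^2 .
\]
The event that both nodes output $1$ has probability at least $1-1/n$
under $P$ and at most $1/n$ under $Q$. By data processing,
$D(P\|Q)\ge(1-1/n)\ln n-\ln2$, and the claim follows.
\end{IEEEproof}

\begin{lemma}
\label{lem:lowradio}
If $\log_2^2n\le\Delta\le n-1$ and MIS is solved in $R$ rounds in the
radio model, then $R=\Omega(\log n\log\Delta)$.
\end{lemma}

\begin{IEEEproof}
Let $\pi$ be the law of a node's tape. For $1\le t\le R$, let $A_t$ be
the set of tapes on which a node that has received nothing transmits in
round $t$. Let $A_0$ be the set of all tapes. Order these $R+1$ sets
greedily, each time taking one that adds the least $\pi$-mass to the
union so far. Call the added masses $a_1,a_2,\dots$.

For $k>0$, call a set \emph{light} if it precedes the first position
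$i$ with $a_i>1/k$, and \emph{heavy} otherwise. If there is no such
position, all sets are light. Let $U_k$ be the union of the light sets.
By the greedy choice, every heavy set $A$ has
\[
x_k(A):=k\,\pi(A\setminus U_k)>1 .
\]
Fix an absolute constant $C_0$ such that
$1-(1+x)e^{-x}\ge e^{-C_0/x}$ for all $x\ge1$, and put
\[
\mu_k=k\,\pi(U_k)+\sum_{A\text{ heavy}}\frac{C_0}{x_k(A)} .
\]

Sum $\mu_k$ over the powers of two $k$ in
$[\log_2n,\ \min\{\Delta,\sqrt n\}/6]$. There are $\Omega(\log\Delta)$
of them. The set in position $i$ contributes $ka_i\le1$ for each $k$ at
which it is light, hence at most $2$ in total. When $k$ doubles, $U_k$
cannot grow, a heavy set remains heavy, and its $x_k$ at least doubles.
Its contributions as a heavy set therefore total at most $2C_0$. So
\[
\sum_k\mu_k\le(2+2C_0)(R+1).
\]
Suppose that $R+1\le c\log n\log\Delta$ for a sufficiently small
constant $c>0$. Then some $k$ has $\mu_k\le\frac14\ln n$. For this $k$
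the set $A_0$ is heavy, since otherwise $\mu_k\ge k\ge\log_2n$.

Form a clique whose size is Poisson with mean $k$, and add isolated
nodes to reach $n$ nodes. The tapes of the clique form a Poisson
process of intensity $k\pi$. Let $G$ be the event that no tape lies in
$U_k$ and that at least two lie in $A\setminus U_k$ for each heavy $A$.
The first condition is independent of the others. The others are
increasing events, and increasing events of a Poisson process are
positively correlated (the Harris--FKG inequality
\cite[Ch.~20]{LP}). Hence
\[
\Pr(G)\ge e^{-\mu_k}\ge n^{-1/4}.
\]

On $G$, the clique has at least two nodes. By induction on the rounds,
it never has exactly one transmitter, so each of its nodes behaves as
if isolated. An isolated node outputs $0$ with probability at most
$1/n$. So the probability that some tape of the clique would give
output $0$ in isolation is at most $k/n\le n^{-1/2}$. The clique has
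more than $\Delta$ nodes with probability at most
$(ek/\Delta)^\Delta\le2^{-\Delta}\le1/n$.

Thus, with probability at least $n^{-1/4}-n^{-1/2}-1/n>1/n$, the graph
is admissible and two adjacent nodes output $1$. For some admissible
clique size the error probability therefore exceeds $1/n$, a
contradiction.
\end{IEEEproof}

\end{document}
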